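\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{de}{Definition}

\title{Rigidity Theorems for $Q$-curvature under Uniform Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that lower bounds on $Q$-curvature pass to $C^0$ limits of smooth metrics, as Gromov showed for scalar curvature. This holds for the fourth order $Q$-curvature in every dimension $n\geq3$, and for the $Q$-curvature of order $2k$ whenever $2k\leq n+1$. More generally, for every polynomial scalar curvature invariant outside two explicit hyperplanes, we determine which of its two one-sided bounds survives uniform convergence. The proof rests on an almost monotonicity formula along the Ricci flow. It also yields a positive energy theorem of every order, with rigidity, for asymptotically Euclidean metrics which are $C^0$-close to the Euclidean one. No hypothesis on the Yamabe invariant is made.
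\end{abstract}

\section{Introduction}

This paper is concerned with the regularity that a lower bound on $Q$-curvature really involves, and with the consequences for the rigidity of asymptotically Euclidean (AE) manifolds. Our model is scalar curvature. Although $R_g$ depends on two derivatives of $g$, Gromov \cite{Gromov} proved that the inequality $R_g\geq\kappa$ is preserved when smooth metrics converge uniformly to a smooth metric. Bamler \cite{Bamler} gave a second proof by Ricci flow, and these results are the basis of the study of scalar curvature for continuous metrics (see \cite{BG}). Upper bounds, by contrast, are not preserved \cite{Lohkamp}.

The fourth order $Q$-curvature of a Riemannian manifold $(M^n,g)$, $n\geq3$, is
\begin{equation}\label{Q4}
Q_4(g)\doteq-\frac{\Delta_gR_g}{2(n-1)}-\frac{2|\Ric_g|^2}{(n-2)^2}+\frac{n^3-4n^2+16n-16}{8(n-1)^2(n-2)^2}R_g^2 .
\end{equation}
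It belongs to the sequence of $Q$-curvatures $Q_{2k}$ attached to the conformally covariant operators $P_{2k}=(-\Delta)^k+\cdots$ of \cite{GJMS}. These are defined by $P_{2k}1=(\frac n2-k)Q_{2k}$, and by continuation in the dimension when $n=2k$ \cite{Branson}. The first of them, $Q_2$, is a positive multiple of $R$.

Several rigidity properties of scalar curvature are known to have fourth order counterparts. Avalos, Laurain and Lira \cite{ALL} proved that an AE manifold with $Q_4\geq0$ and positive Yamabe invariant has non-negative fourth order energy, which vanishes only for Euclidean space. From this, Avalos, Laurain and Marque \cite{ALM} deduced that a Yamabe positive AE manifold is Euclidean if $J_g=0$, where $J_g\doteq-\frac12(DQ_4)_g^*(1)$ is the fourth order analogue of the Ricci tensor. Gong, Kim and Wei \cite[Remark 1.2]{GKW} ask whether the Yamabe hypothesis in the positive mass theorem can be removed or replaced. Without it, Lin and Yuan \cite{LY} showed that a metric with $Q_4\geq0$ which is $C^2$-close to a closed flat metric is flat. Case, Lin and Yuan \cite{CLY} extended this to other invariants, again for metrics whose derivatives are controlled. In orders six and higher, no general positive mass theorem is available \cite{MP}, and the maximum principle can fail \cite{GLW}. Positivity of the mass is known in special cases, such as spherical space forms \cite{Michel} and certain small smooth perturbations of the sphere \cite{GKW2}.

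Our main result is that Gromov's theorem holds for these higher order curvatures.

\begin{theorem}\label{ThmQ}
Let $k\geq2$ and $2k\leq n+1$. Let $g_i$ and $g$ be smooth metrics on an $n$-manifold $M$ with $g_i\to g$ in $C^0_{loc}$, and let $\kappa\in C^0(M)$. If $Q_{2k}(g_i)\geq\kappa$ for all $i$, then $Q_{2k}(g)\geq\kappa$.
\end{theorem}

The statement is local, and nothing is assumed about the derivatives of the $g_i$, their scalar curvature or their Yamabe invariants. We are not aware of an earlier result of this kind for any $k\geq2$.

Conformal covariance plays no role in the argument, which applies to general curvature inequalities. A \emph{natural invariant} is a linear combination $L$ of the constant $1$ and of complete contractions of tensors $\nabla^{j_1}\Rm\otimes\dots\otimes\nabla^{j_l}\Rm$. Such a contraction has \emph{weight} $\sum(j_i+2)$. If $L$ has weight at most $2k$, its component of weight $2k$ can be written as
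\begin{equation}\label{top}
L^{top}=c(L)\,(-\Delta)^{k-1}R+K,
\end{equation}
where each term of $K$ has at least two curvature factors. On $\mathbb{T}^n=(\R/2\pi\mathbb{Z})^n$, consider the metrics
\begin{equation}\label{gs}
g_s\doteq dx_1^2+e^{2s\cos x_1}dx_2^2+e^{-2s\cos x_1}dx_3^2+dx_4^2+\dots+dx_n^2 .
\end{equation}
We define $\sigma(L)$ by requiring that the mean value of $L^{top}(g_s)$ be $\sigma(L)s^2+O(s^3)$. Both $c$ and $\sigma$ are linear in $L$.

\begin{theorem}\label{ThmL}
Let $n\geq3$ and $k\geq2$, and let $L$ be a natural invariant of weight at most $2k$ with $c(L)\neq0$.
\begin{enumerate}
\item If $\sigma(L)<0$, then Theorem \ref{ThmQ} holds with $L$ in place of $Q_{2k}$.
\item There are smooth metrics $g_i$ on $\mathbb{T}^n$ which converge in $C^{k-1}$ to the flat metric $\delta$ and satisfy $L(g_i)\to L(\delta)+\sigma(L)$ uniformly.
\end{enumerate}
Hence, if $\sigma(L)\neq0$, exactly one of the two types of bound $L\geq\kappa$ and $L\leq\kappa$ is preserved by uniform convergence.
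\end{theorem}

For example, $L=-\Delta R+\alpha_1|\Rm|^2+\alpha_2|\Ric|^2+\alpha_3R^2+\alpha_4R$ has $\sigma(L)=4\alpha_1+\alpha_2$. We make no claim when $c(L)\sigma(L)=0$.

We now turn to rigidity. Let $n>2k$, and let $g$ be a smooth metric on $\R^n$ such that
\begin{equation}\label{AE}
|\partial^j(g-\delta)|\leq C_j(1+|x|)^{-\tau-j}\quad\text{for all }j\geq0,\text{ with }\tau>\frac{n-2k}{2}.
\end{equation}
If $Q_{2k}(g)\in L^1$, then (\ref{top}) and the divergence theorem show that the energy
\begin{equation}\label{energy}
\mathcal{E}_{2k}(g)\doteq-\lim_{r\to\infty}\int_{S_r}\partial_\nu\big((-\Delta_g)^{k-2}R_g\big)\,d\omega_g
\end{equation}
exists. For $k=2$ this is the energy $\mathcal{E}(g)$ of \cite{ALL,ALM}.

\begin{theorem}\label{ThmRig}
Let $k\geq2$ and $2k\leq n+1$. There is $\varepsilon_*=\varepsilon_*(n,k)>0$ with the following properties.
\begin{enumerate}
\item Let $(M^n,g_0)$ be closed and flat. A smooth metric $g$ with $|g-g_0|_{g_0}\leq\varepsilon_*$ and $Q_{2k}(g)\geq0$ is flat.
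\item Let $n>2k$, and let $g$ satisfy (\ref{AE}), $|g-\delta|\leq\varepsilon_*$ and $0\leq Q_{2k}(g)\in L^1$. Then $\mathcal{E}_{2k}(g)\geq0$, with equality if and only if $(\R^n,g)$ is isometric to $(\R^n,\delta)$.
\end{enumerate}
\end{theorem}

The first part lowers the hypothesis of Lin and Yuan from $C^2$ to $C^0$ and extends it to higher orders. In the second part, a pointwise pinching of $g$ replaces Yamabe positivity. The constants $C_j$ in (\ref{AE}) are arbitrary, so the curvature may be as large as one wishes. The same replacement can be made in the main theorem of \cite{ALM}.

\begin{corollary}
Let $g$ be a smooth AE metric on $\R^n$, $n\geq5$, of class $W^{3,p}_{-\tau}$ with $p>n$ and $\tau>0$. If $J_g=0$ and $|g-\delta|\leq\frac12\varepsilon_*(n,2)$, then $g$ is flat.
\end{corollary}

Following Bamler, we regularise the metrics by the Ricci flow. His proof applies the maximum principle to $(\partial_t-\Delta)R=2|\Ric|^2$, and this has no analogue for $Q_{2k}$. Moreover, when $n>2k$ the second variation of $\int Q_{2k}$ at a flat metric is indefinite, since conformal directions increase it. We correct this sign by weighting the integral with a power of the Jacobian of the flow. The outcome is the following estimate, which underlies all the results above.

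\begin{theorem}\label{ThmMono}
Let $n\geq3$ and $k\geq2$, and let $L$ be homogeneous of weight $2k$, with $c(L)\neq0$ and $\sigma(L)<0$. There are constants $a\in\R$ and $\varepsilon,c_1,C>0$, depending only on $n$ and $L$, with the following property. If $g(t)$, $t\in[0,T]$, is a smooth Ricci flow on a closed $n$-manifold with
\begin{equation}\label{H}
t^{1+j/2}|\nabla^j\Rm|\leq\varepsilon\qquad\text{for }0\leq j\leq k+1,
\end{equation}
and $v\doteq\exp\big(-a\int_t^TR\,dt'\big)$, then
\[
\int vL\,dV\Big|_{t=0}+c_1\int_0^T\!\!\int v\big(|\nabla^{k-1}\Rm|^2+|\Rm|^{k+1}\big)dV\,dt
\leq\int\Big(L+CT\sum_{j=0}^{k-1}|\nabla^j\Rm|^{\frac{2k+2}{j+2}}\Big)dV\Big|_{t=T}.
\]
\end{theorem}

The right-hand side involves only the regularised metric $g(T)$. Weights with a similar purpose appear in Perelman's $\mathcal{F}$-functional \cite{Perelman}, and in the use of a fixed background volume form in \cite{FM,CLY}. The idea of proving positivity of mass by running the Ricci flow for infinite time was used by Y. Li \cite{YuLi} for the ADM mass. The main difficulty in our setting is that the evolution of $L$ contains many terms of degree three and higher, with no sign. We control them by interpolating in time along each trajectory of the flow.

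The paper is organised as follows. Section 2 collects the algebraic facts we need and proves the second part of Theorem \ref{ThmL}. Section 3 contains the interpolation estimates, and Section 4 proves a localised version of Theorem \ref{ThmMono}. Theorems \ref{ThmQ} and \ref{ThmL} are completed in Section 5. Theorem \ref{ThmRig} and its corollary are proved in Section 6.

\section{Curvature invariants near flat metrics}

We start with a standard reduction (compare \cite{BGO}). In the next lemma, $\simeq$ denotes equality modulo divergences of expressions quadratic in the curvature, and modulo contractions with at least three curvature factors.

\begin{lem}\label{quad}
Let $l\geq1$. Every complete contraction of weight $2l+4$ with two curvature factors is $\simeq$ a linear combination of $|\nabla^l\Ric|^2$ and $|\nabla^lR|^2$. In particular,
\begin{equation}\label{GB}
|\nabla^l\Rm|^2\simeq4|\nabla^l\Ric|^2-|\nabla^lR|^2 .
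\end{equation}
\end{lem}

\begin{proof}
Modulo $\simeq$, derivatives commute and may be moved from one factor to the other. If a derivative index is contracted with a curvature index, move the derivative onto that curvature factor and apply a contracted Bianchi identity. This replaces $\Rm$ by $\Ric$, or $\Ric$ by $R$, so the process terminates. At the end all derivative indices are contracted with each other. By the first Bianchi identity, only $|\nabla^l\Rm|^2$, $|\nabla^l\Ric|^2$ and $|\nabla^lR|^2$ remain.

The second Bianchi identity gives $|\nabla\Rm|^2\simeq2|\mathrm{div}\,\Rm|^2\simeq4|\nabla\Ric|^2-|\nabla R|^2$. The same computation with $l-1$ further derivatives on each factor gives (\ref{GB}).
\end{proof}

Applied to a single curvature factor, the same procedure gives (\ref{top}).

The metrics (\ref{gs}) have determinant one, and $g_s=\delta+sh+O(s^2)$ with $h=2\cos x_1\,(dx_2^2-dx_3^2)$. The tensor $h$ is traceless and divergence free, $\Delta h=-h$, and $|h|^2$ has mean value $4$. Thus
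\begin{equation}\label{linRic}
\Ric_{g_s}=\tfrac s2h+O(s^2),\qquad R_{g_s}=O(s^2).
\end{equation}

\begin{lem}\label{sign}
If $k\geq2$ and $2k\leq n+1$, then $c(Q_{2k})=\frac1{2(n-1)}$ and $\sigma(Q_{2k})<0$.
\end{lem}

\begin{proof}
The value of $c$ is classical \cite{Branson}. For $k=2$, (\ref{Q4}) and (\ref{linRic}) give $\sigma=-2(n-2)^{-2}$. For general $k$ we first assume $n>2k$.

Let $g_+=r^{-2}(dr^2+G_r)$ be the formal Poincar\'e metric of $g_s$ \cite{FG}. It is even in $r$ and determined through order $r^{2k}$. Linearising the Einstein equation in $s$ gives $G_r=\delta+s\psi(r)h+O(s^2)$, where
\[
\psi''-\frac{n-1}{r}\psi'=\psi,\qquad\psi=\sum_ja_jr^{2j},\qquad a_0=1,\qquad a_j=\frac{a_{j-1}}{2j(2j-n)} .
\]
The function $\rho\doteq\frac12\log\det G_r=\sum\rho_jr^{2j}$ is $O(s^2)$. The normal component of the Einstein equation reads $\rho''-\rho'/r=-\frac14|G_r'|^2$. Denoting mean values over $\mathbb{T}^n$ by a bar, we obtain
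\begin{equation}\label{rhok}
2k(2k-2)\,\bar\rho_k=-4s^2\sum_{i+j=k}ij\,a_ia_j+O(s^3).
\end{equation}

Set $\gamma=\frac n2-k$. The function $r^\gamma F$ solves $(\Delta_{g_+}+\gamma(n-\gamma))(r^\gamma F)=0$ if and only if
\[
F''+\frac{1-2k}{r}F'+\rho'F'+\frac{\gamma\rho'}{r}F+\Delta_{G_r}F=0 .
\]
Given $F_0$, this determines $F=\sum_{j<k}F_jr^{2j}$. By \cite{GZ}, the remaining coefficient of $r^{2k-2}$ on the left-hand side equals $(-1)^kb_k^{-1}P_{2k}F_0$, where $b_k=4^{k-1}((k-1)!)^2$. For $F_0=1$ we have $F=1+O(s^2)$, so this coefficient is $\Delta_\delta F_{k-1}+2k\gamma\rho_k+O(s^3)$. Taking mean values and using (\ref{rhok}), we find
\begin{equation}\label{sigmaQ}
\sigma(Q_{2k})=-\frac{2b_k}{k-1}\,(-1)^k\sum_{i=1}^{k-1}i(k-i)\,a_ia_{k-i} .
\end{equation}
The coefficients of $Q_{2k}$ are rational in $n$, and regular for $n\geq2k-1$. Hence (\ref{sigmaQ}) holds for all such $n$. In this range $(-1)^ja_j>0$ for $j\leq k-1$, and the lemma follows.
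\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmL}, part 2]
By (\ref{linRic}) and (\ref{top}), every homogeneous component of $L$ of positive weight is $O(s^2)$ at $g_s$. Write $L^{top}(g_s)=s^2\ell(x_1)+O(s^3)$, so that $\ell$ has mean value $\sigma(L)$. Since $c(L)\neq0$, there is a periodic function $b(x_1)$ with
\[
\ell+(n-1)c(L)(-\partial_1^2)^kb=\sigma(L).
\]
Then $\tilde g_s\doteq(1+s^2b)g_s$ satisfies $L^{top}(\tilde g_s)=\sigma(L)s^2+O(s^3)$. For $i\in\mathbb{N}$, let $g_i$ have components $(\tilde g_s)_{ab}(ix)$, with $s=i^{-k}$. This rescaling multiplies a term of weight $2j$ by $i^{2j}$. Therefore $g_i\to\delta$ in $C^{k-1}$ and $L(g_i)=L(\delta)+\sigma(L)+O(i^{-2})$.
\end{proof}

\section{Interpolation along the Ricci flow}

The flows we use come from the Ricci--DeTurck equation on $\R^n$,
\begin{equation}\label{RDT}
\partial_t\bar g=-2\Ric_{\bar g}+\pounds_W\bar g,\qquad W^l\doteq\bar g^{ij}\Gamma^l_{ij}(\bar g).
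\end{equation}
We recall the following result of Koch and Lamm \cite{KL}; see also \cite{Simon,Bamler,BG}.

\begin{prop}\label{KL}
There is $\varepsilon_0(n)>0$ with the following property. Let $g$ be a smooth metric on $\R^n$ with bounded derivatives and $\|g-\delta\|_\infty\leq\varepsilon_0$. Then (\ref{RDT}) has a solution with $\bar g(0)=g$, smooth on $\R^n\times[0,\infty)$, such that
\[
|\partial^j(\bar g(t)-\delta)|\leq C_j\|g-\delta\|_\infty\,t^{-j/2}\qquad\text{for all }j\geq0 .
\]
The map $g\mapsto\bar g$ commutes with Euclidean isometries, and $\|\bar g(t)-\bar g'(t)\|_\infty\leq C\|g-g'\|_\infty$ for two such initial metrics.
\end{prop}

Given $T>0$, let $\Psi_t$ solve $\partial_t\Psi_t=-W\circ\Psi_t$ with $\Psi_T=\mathrm{Id}$. Then $g(t)\doteq\Psi_t^*\bar g(t)$ is a Ricci flow on $[0,T]$, and
\begin{equation}\label{disp}
g(T)=\bar g(T),\qquad g(0)=\Psi_0^*g,\qquad|\Psi_t(x)-x|\leq C\sqrt T .
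\end{equation}
It satisfies (\ref{H}) with $\varepsilon=C\|g-\delta\|_\infty$. The whole construction descends to closed flat manifolds.

From now on we fix $k\geq2$ and $a\in\R$, and set $m\doteq2k+2$ and $N\doteq2k+4$.

\begin{de}
An \emph{admissible pair} consists of a Ricci flow $(M,g(t))$, smooth for $t\in[0,T]$, and a smooth time-independent function $\eta:M\to[0,1]$, in one of the following two situations.
\begin{enumerate}
\item $M$ is closed.
\item $M=\R^n$ with $n>2k$, $\eta\equiv1$, the metrics $g(t)$ are uniformly equivalent to $\delta$, and $|\nabla^j\Rm|\leq C_j(1+|x|)^{-\tau-2-j}$ for all $j$ and some $\tau>\frac{n-2k}2$.
\end{enumerate}
\end{de}

Given an admissible pair, we define on $\{\eta>0\}$
\[
\varphi\doteq N\log\eta-a\int_t^TR\,dt',\qquad v\doteq e^\varphi,\qquad f\doteq\Delta\varphi-aR,
\]
and extend $v$ by zero. We call $\nabla^{w-2}\Rm$, for $w\geq2$, and $\nabla^w\varphi$, for $w\geq1$, the \emph{fields of weight $w$}. A \emph{monomial} is a complete contraction of a product of fields, and its weight is the sum of their weights.

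We have $\partial_t\varphi=aR$ and $\partial_t(v\,dV)=(a-1)R\,v\,dV$. The standard commutation formulae give
\begin{align}
\partial_t\nabla^{w-2}\Rm&=\Delta\nabla^{w-2}\Rm+\sum_{i+j=w+2}\nabla^{i-2}\Rm*\nabla^{j-2}\Rm,\label{evRm}\\
\partial_t\nabla^w\varphi&=a\nabla^wR+\sum_{i+j=w+2}\nabla^i\varphi*\nabla^{j-2}\Rm,\label{evphi}
\end{align}
where the sums run over products of fields. From $\partial_t\Delta=2\langle\Ric,\nabla^2\,\cdot\,\rangle$ and $\partial_tR=\Delta R+2|\Ric|^2$ we also obtain
\begin{equation}\label{evf}
\partial_tf=2\langle\Ric,\nabla^2\varphi\rangle-2a|\Ric|^2 .
\end{equation}
The absence of a linear term in (\ref{evf}) is what motivates the definition of $\varphi$.

All the integrals and integrations by parts below are legitimate. In the first situation, $v$ times a product of fields whose $\varphi$-factors have total weight at most $m$ is $\eta^2$ times a smooth tensor. In the second, (\ref{evphi}) shows that a field of weight $w$ is $O(|x|^{-\tau-w})$. Every integrand will then be $O(|x|^{-2\tau-2k})$, and $2\tau+2k>n$.

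Let us introduce the scale invariant quantities
\begin{gather*}
X_w\doteq t^{w/2}|\nabla^{w-2}\Rm|\quad(2\leq w\leq k+3),\qquad Y_w\doteq t^{w/2}|\nabla^w\varphi|\quad(1\leq w\leq k+1),\\
Z\doteq t^{(k+1)/2}|\nabla^{k-1}f|,
\end{gather*}
and the measure $d\mu\doteq t^{-k-1}v\,dV\,dt$ on $M\times(0,T)$. Condition (\ref{H}) says that $X_w\leq\varepsilon$. We set $D_w\doteq\int X_w^2\,d\mu$, $D\doteq D_{k+1}$, and
\begin{align*}
A&\doteq\int\Big(\sum_{w=2}^kX_w^{m/w}+\sum_{w=1}^kY_w^{m/w}+Z^2\Big)d\mu,\\
H&\doteq D_{k+1}+D_{k+2}+D_{k+3}+\int Y_{k+1}^2\,d\mu,\\
B&\doteq T\int v\Big(\sum_{w=2}^{k+1}|\nabla^{w-2}\Rm|^{m/w}+\sum_{w=1}^{k+1}|\nabla^w\varphi|^{m/w}\Big)dV\Big|_{t=T}.
\end{align*}
These are finite, because the flow is smooth up to $t=0$. For a field of weight $w\leq k+1$, the powers of $t$ in $X_w^{m/w}d\mu$ and $Y_w^{m/w}d\mu$ cancel. For instance, $D=\int_0^T\!\int v|\nabla^{k-1}\Rm|^2\,dV\,dt$.

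\begin{prop}\label{interp}
There are $\varepsilon_1,\theta,C>0$, depending only on $n$, $k$ and $a$, such that every admissible pair satisfying (\ref{H}) with $\varepsilon\leq\varepsilon_1$ obeys
\[
H\leq C(D+B),\qquad A\leq C\varepsilon^\theta D+CB .
\]
\end{prop}

The proof uses two elementary lemmas. We write $\hat w\doteq\min\{w,k+1\}$.

\begin{lem}\label{prod}
Assume (\ref{H}) with $\varepsilon\leq1$. Let $\Pi=Y_j^{\,\beta}\prod_iX_{w_i}^{\alpha_i}$, where the exponents are non-negative and satisfy
\[
\beta j\leq m<\beta j+\sum_i\alpha_i\hat w_i .
\]
Then $\int\Pi\,d\mu\leq C\varepsilon^\theta(A+H)$, where $\theta>0$ depends only on the exponents and indices.
\end{lem}

\begin{proof}
Choose $\lambda\in[0,1)$ with $\beta j+\lambda\sum\alpha_i\hat w_i=m$, and let $\theta=(1-\lambda)\sum\alpha_i$. By (\ref{H}) and Young's inequality,
\[
\Pi\leq\varepsilon^\theta\,Y_j^{\,\beta}\prod_iX_{w_i}^{\lambda\alpha_i}\leq\varepsilon^\theta\Big(Y_j^{m/j}+\sum_iX_{w_i}^{m/\hat w_i}\Big).\qedhere
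\]
\end{proof}

\begin{lem}\label{Hardy}
Assume $|a-1|\,t|R|\leq\frac12$. Let $F$ be a field of weight $w\leq k+1$, or let $F=\nabla^{k-1}f$ and $w=k+1$. With $q=m/w$,
\[
\int\big(t^{w/2}|F|\big)^q\,d\mu\leq CB+C\int\big|t^{1+w/2}\partial_t|F|\big|^q\,d\mu .
\]
\end{lem}

\begin{proof}
Fix a point with $\eta>0$, and let $\omega(t)$ be the density of $v\,dV_{g(t)}$ with respect to $dV_{g(T)}$ at that point. Then $|t\,\partial_t\log\omega|\leq\frac12$. Hence, for almost every $t$,
\[
\partial_t\big(t|F|^q\omega\big)\geq\tfrac12|F|^q\omega-q|F|^{q-1}\big|t\,\partial_t|F|\big|\,\omega\geq\tfrac14|F|^q\omega-C\big|t\,\partial_t|F|\big|^q\omega .
\]
Integrate over $[0,T]$, and then over $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{interp}]
We first apply Lemma \ref{Hardy}. By (\ref{evRm})--(\ref{evf}), the quantity $\big|t^{1+w/2}\partial_t|F|\big|$ is bounded by a constant times
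\[
\begin{array}{ll}
X_{w+2}+\sum_{i+j=w+2}X_iX_j & \text{if }F=\nabla^{w-2}\Rm,\quad 2\leq w\leq k,\\[3pt]
X_{w+2}+\sum_{i+j=w+2}Y_iX_j & \text{if }F=\nabla^w\varphi,\quad 1\leq w\leq k+1,\\[3pt]
\sum_{i+j=k+3}(X_iX_j+Y_iX_j) & \text{if }F=\nabla^{k-1}f,\quad w=k+1 .
\end{array}
\]
The time derivative of the metric in $|F|$ contributes a term $X_2\,t^{w/2}|F|$, which is included in these sums.

In each product we have $\hat\imath+\hat\jmath>w$. Also $i\leq w$ whenever $Y_i$ occurs, because $j\geq2$. Thus Lemma \ref{prod} applies to the $q$-th power of each product. It also applies to $X_{w+2}^q$ when $w\leq k$. The only remaining term is $X_{k+3}^2$, which occurs for $F=\nabla^{k+1}\varphi$. Therefore
\begin{equation}\label{i1}
A\leq C\varepsilon^\theta(A+H)+CB,\qquad\int Y_{k+1}^2\,d\mu\leq CD_{k+3}+C\varepsilon^\theta(A+H)+CB .
\end{equation}

Next, let $w\in\{k+1,k+2\}$ and $F=\nabla^{w-2}\Rm$. By (\ref{evRm}),
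\[
(\partial_t-\Delta)|F|^2\leq-2|\nabla F|^2+C|F|\sum_{i+j=w+2}|\nabla^{i-2}\Rm||\nabla^{j-2}\Rm| .
\]
Multiply by $t^{w-k}v$ and integrate over $M\times[0,T]$. The boundary term at $t=0$ vanishes, and the one at $t=T$ has a favourable sign. For the Laplacian we use
\[
\int v\Delta|F|^2\,dV\leq2\int v|\nabla\varphi||F||\nabla F|\,dV\leq\int v\big(|\nabla F|^2+|\nabla\varphi|^2|F|^2\big)dV .
\]
This gives
\[
D_{w+1}\leq CD_w+C\int\Big(Y_1^2X_w^2+\sum_{i+j=w+2}X_i^2X_j^2\Big)d\mu .
\]
Here $\hat w=k+1$ and $\hat\imath+\hat\jmath>k+1$, so Lemma \ref{prod} bounds the last integral by $C\varepsilon^\theta(A+H)$. Combining the two values of $w$ with (\ref{i1}), we find
\[
H\leq CD+C\varepsilon^\theta(A+H)+CB .
\]
For small $\varepsilon$, this inequality and the first one in (\ref{i1}) give the result.
\end{proof}

\section{The weighted total curvature, proof of Theorem \ref{ThmMono}}

Let $L$ be homogeneous of weight $2k$, and write $c=c(L)$. By (\ref{top}), $L=-\Delta u+K$ with $u\doteq c(-\Delta)^{k-2}R$. For an admissible pair, we define
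\begin{equation}\label{I}
I(t)\doteq\int(-u\Delta v+vK)\,dV=\int v\big(-u\Delta\varphi-u|\nabla\varphi|^2+K\big)\,dV .
\end{equation}
On a closed manifold $I=\int vL\,dV$. On $\R^n$ the two integrals differ by a flux at infinity, which will be the energy.

By a \emph{cubic term} we mean a linear combination of integrals $\int v\,\Pi\,dV$, where $\Pi$ is a monomial of weight $m$ with at least three factors, and the coefficients depend only on $n$, $L$ and $a$. We write $\equiv$ for equality modulo cubic terms.

\begin{lem}\label{cubic}
Let $\mathcal{C}(t)$ be a cubic term. For every $\zeta>0$,
\[
\int_0^T|\mathcal{C}(t)|\,dt\leq\zeta H+C_\zeta A .
\]
\end{lem}

\begin{proof}
If some factor has weight greater than $k+1$, integrate by parts until its weight is $k+1$. Each derivative falls either on another factor or on $v$, in which case it creates a factor $\nabla\varphi$. The total weight is unchanged, and the number of factors does not decrease. We may thus assume that all factors have weight at most $k+1$.

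There are at least three factors and their weights add up to $2k+2$. Hence at most one has weight $k+1$, and the others have weight at most $k$. The claim follows from Young's inequality, with exponent $m/w$ for a factor of weight $w$.
\end{proof}

\begin{lem}\label{deriv}
There is a constant $\beta$, depending only on $n$ and $L$, such that
\[
I'\equiv\int v\Big(-2\sigma(L)|\nabla^{k-1}\Ric|^2+(\beta+2ac)|\nabla^{k-1}R|^2+c\,\langle\nabla^{k-1}R,\nabla^{k-1}f\rangle\Big)dV .
\]
\end{lem}

\begin{proof}
Differentiating a monomial in time raises its weight by two and does not decrease its number of factors. Differentiating $v\,dV$ adds a factor $R$. So only the terms of (\ref{I}) with exactly two factors matter. In a monomial of weight $m$ with two factors, we may commute derivatives and integrate by parts as if the metric were flat and $v$ were constant, since the errors are cubic terms.

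Up to products of two fields, $\partial_tu=\Delta u$ and $\partial_t\Delta\varphi=a\Delta R$. Since $\Delta\varphi=aR+f$, we obtain
\begin{align*}
\frac d{dt}\int v(-u\Delta\varphi)\,dV&\equiv\int v\big(-(aR+f)\Delta u-a\,u\Delta R\big)dV\\
&\equiv\int v\big(2ac|\nabla^{k-1}R|^2+c\,\langle\nabla^{k-1}R,\nabla^{k-1}f\rangle\big)dV .
\end{align*}
The expression $\partial_tK$ is a natural invariant of weight $m$ whose terms have at least two curvature factors. Lemma \ref{quad}, with $l=k-1\geq1$, gives constants $\alpha$ and $\beta$, independent of $a$, such that
\[
\frac d{dt}\int vK\,dV\equiv\int v\big(\alpha|\nabla^{k-1}\Ric|^2+\beta|\nabla^{k-1}R|^2\big)dV .
\]

To find $\alpha$, take $a=0$, $\eta\equiv1$ and the flow starting at $g_s$. By (\ref{linRic}), the above formula gives $I'(0)=\alpha s^2|\mathbb{T}^n|+O(s^3)$. On the other hand, the functional $\int K\,dV$ vanishes to second order at $\delta$, and equals $\sigma(L)s^2|\mathbb{T}^n|+O(s^3)$ at $g_s=\delta+sh+O(s^2)$. The initial velocity of the flow is $-sh+O(s^2)$. Hence $I'(0)=-2\sigma(L)s^2|\mathbb{T}^n|+O(s^3)$, and $\alpha=-2\sigma(L)$.
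\end{proof}

We can now prove the localised form of Theorem \ref{ThmMono}.

\begin{theo}\label{mono}
Assume that $c(L)\neq0$ and $\sigma(L)<0$, and fix $a$ with $\beta+2ac\geq0$. There are $\varepsilon,c_1,C>0$, depending only on $n$, $L$ and $a$, such that every admissible pair satisfying (\ref{H}) obeys
\begin{equation}\label{main}
I(0)+c_1(A+H)\leq I(T)+CB .
\end{equation}
\end{theo}

\begin{proof}
By (\ref{GB}),
\[
\int v|\nabla^{k-1}\Ric|^2\,dV\equiv\frac14\int v\big(|\nabla^{k-1}\Rm|^2+|\nabla^{k-1}R|^2\big)dV .
\]
Insert this in Lemma \ref{deriv}, discard the non-negative multiples of $|\nabla^{k-1}R|^2$, and integrate in time. The term containing $f$ is bounded by $\zeta D+C_\zeta\int Z^2\,d\mu$, and the cubic terms are handled by Lemma \ref{cubic}. With $\sigma=\sigma(L)$, we obtain for every $\zeta>0$
\[
I(T)-I(0)\geq\frac{|\sigma|}2D-\zeta H-C_\zeta A\geq\Big(\frac{|\sigma|}2-C\zeta-C'_\zeta\varepsilon^\theta\Big)D-C'_\zeta B ,
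\]
where the second step uses Proposition \ref{interp}. Choose first $\zeta$, and then $\varepsilon$, so that the bracket is at least $|\sigma|/4$. Since $A+H\leq C(D+B)$, inequality (\ref{main}) follows.
\end{proof}

Note that
\begin{equation}\label{lower}
A+H\geq\int_0^T\!\!\int v\big(|\nabla^{k-1}\Rm|^2+|\Rm|^{k+1}\big)dV\,dt .
\end{equation}
When $\eta\equiv1$ we have $\varphi=0$ at $t=T$. Thus Theorem \ref{ThmMono} is the case of Theorem \ref{mono} in which $M$ is closed and $\eta\equiv1$.

\section{Uniform limits, proofs of Theorems \ref{ThmQ} and \ref{ThmL}}

We first allow terms of lower weight in the invariant.

\begin{lem}\label{low}
Let $L$ have weight at most $2k$, with $c(L)\neq0$ and $\sigma(L)<0$. There are $\varepsilon,T_0,C>0$ with the following property. Consider an admissible pair on a closed manifold which satisfies (\ref{H}), with $T\leq T_0$. If $L(g(0))\geq0$ on the support of $\eta$, then
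\begin{equation}\label{lowineq}
0\leq\int\eta^N\big(L(g(T))+CT\big)\,dV_{g(T)}+CB .
\end{equation}
\end{lem}

\begin{proof}
Take $a$, $\varepsilon$, $c_1$ and $I$ from Theorem \ref{mono}, applied to $L^{top}$. Let $S$ be a natural invariant of weight at most $2k-2$. The time derivative of $\int vS\,dV$ is a combination of integrals of $v$ against monomials of weight at most $2k$. Integrating by parts as in Lemma \ref{cubic}, we may assume that each factor has weight at most $k+1$. Since $2k<m$, Young's inequality gives, for every $\zeta>0$,
\begin{equation}\label{S}
\int_0^T\Big|\frac d{dt}\int vS\,dV\Big|\,dt\leq\zeta(A+H)+C_\zeta T\max_{[0,T]}V,\qquad V(t)\doteq\int v\,dV .
\end{equation}
Taking $S=1$, $\zeta=1$ and $T_0$ small, we find $\max V\leq2V(T)+2(A+H)$. Now apply (\ref{S}) with $S=L-L^{top}$ and $\zeta=c_1/2$, and add (\ref{main}). This yields
\[
0\leq\int vL\,dV\Big|_{t=0}\leq\int vL\,dV\Big|_{t=T}+CB+CT\,V(T)+\Big(CT-\frac{c_1}2\Big)(A+H).
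\]
The last term is non-positive if $T_0$ is small, and $v=\eta^N$ at $t=T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmL}, part 1]
Suppose that $L(g)(x_0)<\kappa(x_0)$ at some point $x_0$. After subtracting a constant from $L$, there is a neighbourhood of $x_0$ on which $L(g_i)\geq0$ for all $i$, while $L(g)<0$. Choose coordinates centred at $x_0$ with $g(x_0)=\delta$, and a small ball $B_{2r}$ in this neighbourhood. Let $\chi:\R^n\to[0,1]$ be smooth, supported in $B_{2r}$ and equal to one on $B_r$. We regard
\[
g_i'\doteq\delta+\chi(g_i-\delta),\qquad g'\doteq\delta+\chi(g-\delta)
\]
as metrics on $\mathbb{T}^n$. If $r$ is small and $i$ is large, they are so close to $\delta$ in $C^0$ that Proposition \ref{KL} applies and the associated Ricci flows satisfy (\ref{H}) with the constant of Lemma \ref{low}. Let $\bar g_i(t)$ and $\bar g(t)$ be the corresponding solutions of (\ref{RDT}).

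Fix a smooth $\eta:\mathbb{T}^n\to[0,1]$, not identically zero and supported in $B_{r/2}$. By (\ref{disp}), if $T$ is small, independently of $i$, the diffeomorphism $\Psi_0$ associated with $\bar g_i$ maps the support of $\eta$ into $B_r$. Thus the Ricci flow $\Psi_t^*\bar g_i(t)$ has $L\geq0$ on the support of $\eta$ at $t=0$. Hence (\ref{lowineq}) holds with $g(T)=\bar g_i(T)$.

Fix such a $T$. By Proposition \ref{KL}, the metrics $\bar g_i(T)$ converge uniformly to $\bar g(T)$ and have uniformly bounded derivatives, so they converge smoothly. Moreover, $\bar g(T)\to g'$ smoothly as $T\to0$. Since $|\nabla^w\log\eta|\leq C\eta^{-w}$ and $N\geq m$, it follows that $\limsup_{i\to\infty}B\leq C'T$, with $C'$ independent of $T$. Letting first $i\to\infty$ and then $T\to0$ in (\ref{lowineq}), we obtain
\[
\int\eta^NL(g)\,dV_g\geq0 .
\]
This contradicts $L(g)<0$ on $B_r$.
\end{proof}

The last assertion of Theorem \ref{ThmL} follows by applying its two parts to $L$ and $-L$. Theorem \ref{ThmQ} follows from part 1 and Lemma \ref{sign}.

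\section{Zero energy and pinched means flat}

In this section $L=Q_{2k}$ and $\eta\equiv1$, and $a$ is as in Theorem \ref{mono}. We choose $\varepsilon_*$ so small that Proposition \ref{KL} applies and the resulting flows satisfy the hypothesis of Theorem \ref{mono}, as well as $|a|\,t|R|\leq\frac12$. Since the flows exist for all time, we may let $T\to\infty$. For different values of $T$ they differ only by a fixed diffeomorphism.

\begin{proof}[Proof of Theorem \ref{ThmRig}, part 1]
The volumes of the metrics $\bar g(T)$ are bounded, and $|\nabla^j\Rm|\leq C_jT^{-1-j/2}$ at time $T$. Thus $|I(T)|+B\leq CT^{-k}$. We also have $I(0)\geq0$ and $v\geq(t/T)^{1/2}$. For $T\geq1$, (\ref{main}) and (\ref{lower}) give
\[
T^{-1/2}\int_0^1\!\!\int t^{1/2}|\Rm|^{k+1}\,dV\,dt\leq CT^{-k}.
\]
The double integral does not depend on $T$, so it vanishes, and $g$ is flat.
\end{proof}

For the AE case we need the decay of the flow. We may assume that $\tau\leq\frac{n-3}2$, because $\frac{n-2k}2\leq\frac{n-4}2$.

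\begin{lem}\label{decay}
Let $g$ satisfy (\ref{AE}) and $|g-\delta|\leq\varepsilon_*$, with $\varepsilon_*$ small in terms of $n$. Then
\[
|\partial^j(\bar g(t)-\delta)|\leq C_j\varrho^{-\tau-j}\quad\text{for all }j\geq0,\qquad\text{where }\varrho^2\doteq1+|x|^2+t .
\]
The constants $C_j$ may depend on $g$.
\end{lem}

\begin{proof}
Let $e\doteq\bar g-\delta$ and $\mathcal{L}\doteq\partial_t-\bar g^{ij}\partial_i\partial_j$. Equation (\ref{RDT}) has the form
\begin{equation}\label{lin}
\mathcal{L}e=\bar g^{-1}*\bar g^{-1}*\partial e*\partial e .
\end{equation}
As $|e|\leq C\varepsilon_*$, it follows that $\mathcal{L}|e|^2\leq0$ (compare \cite{Simon}). On the other hand,
\[
\mathcal{L}\varrho^{-2\tau}\geq\tau\varrho^{-2\tau-2}\big(2n-1-4(\tau+1)-C\varepsilon_*\big)\geq0 .
\]
The maximum principle for bounded functions gives $|e|\leq C\varrho^{-\tau}$.

Given $(x,t)$, rescale parabolically by $\varrho=\varrho(x,t)$ the cylinder $B(x,\varrho/4)\times[\max\{0,t-\varrho^2/16\},t]$. On this cylinder the function $1+|x|^2+t$ is comparable to $\varrho^2$. If the cylinder meets the initial slice, all derivatives of the rescaled initial data are $O(\varrho^{-\tau})$ by (\ref{AE}). The local derivative estimates for (\ref{RDT}) \cite{Shi,Simon} bound all derivatives of the rescaled solution on a smaller cylinder. We may then regard (\ref{lin}) as a linear system for $e$ with controlled coefficients, and the Schauder estimates give the claim.
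\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmRig}, part 2]
By Lemma \ref{decay} and (\ref{disp}), the flow on $[0,T]$ is admissible for every $T$.

At time $T$ we have $v=1$, so $I(T)=\int K\,dV$. Both $|K|$ and $T|\nabla^{w-2}\Rm|^{m/w}$, for $w\leq k+1$, are then bounded by $C\varrho^{-2\tau-2k}$. Therefore
\[
|I(T)|+B\leq CT^{\frac n2-k-\tau}\longrightarrow0\qquad\text{as }T\to\infty .
\]

At time $0$ we identify $g(0)$ with $g$ through $\Psi_0$, and use
\[
-u\Delta v+vK=v\,Q_{2k}+\mathrm{div}(v\nabla u-u\nabla v).
\]
For fixed $T$ we have $v-1=O(|x|^{-\tau-2})$ and $\nabla v=O(|x|^{-\tau-3})$. Hence only the flux of $\nabla u$ survives at infinity, and by (\ref{energy})
\[
I(0)=\int v\,Q_{2k}(g)\,dV_g-\frac{\mathcal{E}_{2k}(g)}{2(n-1)}\geq-\frac{\mathcal{E}_{2k}(g)}{2(n-1)} .
\]

Finally, Lemma \ref{decay} gives $|R|\leq C(1+t)^{-1-\tau/2}$. Thus $v\geq c_2$ for a constant $c_2>0$ which depends on $g$ but not on $T$. Letting $T\to\infty$ in (\ref{main}) and using (\ref{lower}), we conclude that
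\[
\frac{\mathcal{E}_{2k}(g)}{2(n-1)}\geq c_1c_2\int_0^\infty\!\!\int\big(|\nabla^{k-1}\Rm|^2+|\Rm|^{k+1}\big)dV\,dt\geq0 .
\]
If $\mathcal{E}_{2k}(g)=0$, then $g$ is flat. Being complete and simply connected, $(\R^n,g)$ is then isometric to Euclidean space. The converse is clear from (\ref{energy}).
\end{proof}

\begin{proof}[Proof of the Corollary]
We use three facts from \cite{ALM}. First, there are harmonic coordinates $y$ near infinity with $|y-x|=o(|x|)$ and $\partial(y-x)=o(1)$. Second, if $J_g=0$, then in these coordinates $g-\delta\in W^{l,p}_{-\tau'}$ for all $l$ and all $\tau'<n-4$ \cite[Theorem 3]{ALM}. Third, $J_g=0$ implies $Q_4(g)=0$ and $\mathcal{E}_4(g)=0$ \cite[Theorem 2]{ALM}.

Let $\chi$ be a smooth function which vanishes on $[0,1]$ and equals one on $[2,\infty)$, and set $\Xi(x)\doteq x+\chi(|x|/r)(y(x)-x)$. As $r\to\infty$, $d\Xi$ tends uniformly to the identity. For large $r$, the map $\Xi$ is therefore a diffeomorphism of $\R^n$ and $|\Xi_*g-\delta|\leq\varepsilon_*$. By the weighted Sobolev embedding, $\Xi_*g$ satisfies (\ref{AE}) with $k=2$. The equality case of Theorem \ref{ThmRig} shows that it is flat.
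\end{proof}

\begin{thebibliography}{99}
\bibitem{ALL} R. Avalos, P. Laurain and J. H. Lira, A positive energy theorem for fourth-order gravity, \emph{Calc. Var.} 61 (2022), 48.
\bibitem{ALM} R. Avalos, P. Laurain and N. Marque, Rigidity theorems for asymptotically Euclidean $Q$-singular spaces, arXiv preprint (2022).
\bibitem{Bamler} R. Bamler, A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature, \emph{Math. Res. Lett.} 23 (2016), 325--337.
\bibitem{Branson} T. Branson, Sharp inequalities, the functional determinant, and the complementary series, \emph{Trans. Amer. Math. Soc.} 347 (1995), 3671--3742.
\bibitem{BGO} T. Branson, P. Gilkey and B. {\O}rsted, Leading terms in the heat invariants, \emph{Proc. Amer. Math. Soc.} 109 (1990), 437--450.
\bibitem{BG} P. Burkhardt-Guim, Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow, \emph{Geom. Funct. Anal.} 29 (2019), 1703--1772.
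\bibitem{CLY} J. S. Case, Y.-J. Lin and W. Yuan, Conformally variational Riemannian invariants, \emph{Trans. Amer. Math. Soc.} 371 (2019), 8217--8254.
\bibitem{FG} C. Fefferman and C. R. Graham, \emph{The Ambient Metric}, Annals of Mathematics Studies 178, Princeton University Press, 2012.
\bibitem{FM} A. Fischer and J. Marsden, Deformations of the scalar curvature, \emph{Duke Math. J.} 42 (1975), 519--547.
\bibitem{GKW} L. Gong, S. Kim and J. Wei, Compactness and non-compactness theorems of the fourth-order and sixth-order constant $Q$-curvature problems, arXiv:2502.14237.
\bibitem{GKW2} L. Gong, S. Kim and J. Wei, Noncompactness for the constant $Q_{2N}$-curvature problem, arXiv:2610.07992.
\bibitem{GLW} L. Gong, M. Li and J. Wei, A counterexample to a strong maximum principle for the sixth-order GJMS operator, arXiv:2608.24148.
\bibitem{GJMS} C. R. Graham, R. Jenne, L. Mason and G. Sparling, Conformally invariant powers of the Laplacian I: Existence, \emph{J. London Math. Soc.} 46 (1992), 557--565.
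\bibitem{GZ} C. R. Graham and M. Zworski, Scattering matrix in conformal geometry, \emph{Invent. Math.} 152 (2003), 89--118.
\bibitem{Gromov} M. Gromov, Dirac and Plateau billiards in domains with corners, \emph{Cent. Eur. J. Math.} 12 (2014), 1109--1156.
\bibitem{KL} H. Koch and T. Lamm, Geometric flows with rough initial data, \emph{Asian J. Math.} 16 (2012), 209--235.
\bibitem{YuLi} Y. Li, Ricci flow on asymptotically Euclidean manifolds, \emph{Geom. Topol.} 22 (2018), 1837--1891.
\bibitem{LY} Y.-J. Lin and W. Yuan, Deformations of $Q$-curvature I, \emph{Calc. Var.} 55 (2016), 101.
\bibitem{Lohkamp} J. Lohkamp, Curvature $h$-principles, \emph{Ann. of Math.} 142 (1995), 457--498.
\bibitem{MP} S. Mazumdar and B. Premoselli, Compactness of conformal metrics with constant $Q$-curvature of higher order, arXiv:2510.00888.
\bibitem{Michel} B. Michel, Masse des op\'erateurs GJMS, arXiv:1012.4414.
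\bibitem{Perelman} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
\bibitem{Shi} W.-X. Shi, Deforming the metric on complete Riemannian manifolds, \emph{J. Differential Geom.} 30 (1989), 223--301.
\bibitem{Simon} M. Simon, Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature, \emph{Comm. Anal. Geom.} 10 (2002), 1033--1074.
\end{thebibliography}

\end{document}
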